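\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\eps}{\epsilon}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bH}{\bar H}
\newcommand{\hH}{\hat H}

\title{A Newton-CG Algorithm with Optimal Complexity\\ for Approximate Second-Order Optimality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many gradients and Hessian-vector products are needed to find an approximate second-order stationary point of a nonconvex function of $n$ variables with Lipschitz gradient and Hessian. For tolerances $\eps$ on the gradient and $\sqrt\eps$ on the curvature, and for $n\ge C\log^2(1/\eps)$, the answer is
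$\Theta(\min\{\eps^{-7/4}\log n,\ \eps^{-3/2}n^{1/3}\log^{2/3}n\})$.
The upper bound is attained by a preconditioned Newton-CG method, and the lower bound holds for all randomized algorithms. Our bounds also match, up to absolute constants, for looser curvature tolerances. For tighter ones, the same method reduces the factor $n^{1/3}$ to as little as $n^{1/5}$; there we have no matching lower bound.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $f:\R^n\to\R$ be smooth, bounded below, and possibly nonconvex. A realistic goal in minimizing $f$ is a point $x$ with
\begin{equation}\label{eq:goal}
\|\nabla f(x)\|\le\eps_g,\qquad \lmin(\nabla^2f(x))\ge-\eps_H,
\end{equation}
and a natural measure of cost is the number of gradients and Hessian-vector products used. Royer, O'Neill, and Wright \cite{ROW} proved that a safeguarded Newton-conjugate gradient (Newton-CG) method reaches such a point, with high probability, at cost
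\begin{equation}\label{eq:ROW}
\tilde O\big(\min\{n,\eps_H^{-1/2}\}\max\{\eps_g^{-3}\eps_H^3,\eps_H^{-3}\}\big).
\end{equation}
For the usual choice $\eps_g=\eps$, $\eps_H\asymp\sqrt\eps$, this is $\tilde O(\min\{\eps^{-7/4},n\eps^{-3/2}\})$. Later work settled the cost of meeting the gradient condition alone. To our knowledge, the cost of meeting both conditions has remained open. In particular, it was not known whether a factor $\log n$ must be paid throughout the run, or only once at the end.

\emph{We give a Newton-CG method that improves on \eqref{eq:ROW}, and prove that it is optimal up to an absolute constant when $\eps_H$ is at least of order $\sqrt{\eps_g}$.} For the usual tolerances, the optimal cost is
\begin{equation}\label{eq:headline}
\Theta\big(\min\{\eps^{-7/4}\log n,\ \eps^{-3/2}n^{1/3}\log^{2/3}n\}\big).
\end{equation}
Thus second-order stationarity is strictly harder than first-order stationarity, by a factor $\log n$ in high dimension and $\log^{2/3}n$ in moderate dimension. When $\eps_H$ is much smaller than $\sqrt{\eps_g}$, the method has a still better dependence on $n$. For $\eps_g=\eps_H=\eps$ its cost is
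\begin{equation}\label{eq:equal}
O\big(\min\{\eps^{-7/2}\log n,\ \eps^{-3}n^{1/5}\log^{4/5}n\}\big),
\end{equation}
where \eqref{eq:ROW} gives $\tilde O(\min\{\eps^{-7/2},n\eps^{-3}\})$.

Section~\ref{sec:rw} reviews earlier work and Section~\ref{sec:algo} presents the method. Section~\ref{sec:wcc} contains the upper bound (Theorem~\ref{th:upper}) and the lower bound (Theorem~\ref{th:lower}). Section~\ref{sec:disc} lists what remains open. The two constructions behind the lower bound are in the appendices.

\paragraph{Assumptions, Background, Notation.}
Norms are Euclidean or spectral, and $\|\cdot\|_F$ is the Frobenius norm. The letters $c,C$ denote positive absolute constants that may change from line to line.

\begin{assumption}\label{as:f}
The function $f$ is twice differentiable on $\R^n$, with $n\ge2$. It satisfies $f(x_0)-\inf f\le\Delta$ and $\|\nabla^2f\|\le U_H$, and its Hessian is $L_H$-Lipschitz.
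\end{assumption}

An \emph{oracle call} at $(x,v)$ returns $f(x)$, $\nabla f(x)$, and $\nabla^2f(x)v$. Only oracle calls are counted. We allow $\eps_H=\infty$, which is the first-order problem. With $\bar\eps=\min\{\eps_g,\eps_H^2/L_H\}$, define
\[
N=\frac{\Delta\sqrt{L_H}}{\bar\eps^{3/2}},\qquad
\kappa=\frac{U_H}{\sqrt{L_H\bar\eps}},\qquad
\rho=\frac{\eps_H}{\sqrt{L_H\bar\eps}},\qquad
G=\frac{\eps_g}{\bar\eps},\qquad
\ell=1+\rho^{-7/2}\ln n .
\]
Both $\rho$ and $G$ are at least $1$, and one of them equals $1$.

\begin{assumption}\label{as:small}
The tolerances are small: for a suitably large absolute constant $C$, we have $\min\{\kappa,N^{1/3}\}\ge C$, and $\min\{\kappa,N^{1/3}\}\ge C\rho$ if $\rho<\infty$.
\end{assumption}

From Section~\ref{sec:algo} on, we rescale $x$ and $f$ so that $L_H=\bar\eps=1$. Then $(\Delta,U_H,\eps_g,\eps_H)=(N,\kappa,G,\rho)$. Any function $\varphi$ with $1$-Lipschitz Hessian satisfies, with $g=\nabla\varphi(x)$ and $H=\nabla^2\varphi(x)$,
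\begin{equation}\label{eq:taylor}
\varphi(x+d)\le\varphi(x)+g^\top d+\tfrac12d^\top Hd+\tfrac16\|d\|^3,\qquad
\|\nabla\varphi(x+d)-g-Hd\|\le\tfrac12\|d\|^2 .
\end{equation}
We also use the polynomial $p_s$ of degree $s$ defined by $p_s(\sin^2\vartheta)=\sin((2s+1)\vartheta)/((2s+1)\sin\vartheta)$, which is classical in the study of residual norms \cite{Nem}. It satisfies
\begin{equation}\label{eq:ps}
p_s(0)=1,\qquad |p_s(\lambda)|\le1,\qquad \sqrt\lambda\,|p_s(\lambda)|\le\frac1{2s+1}\qquad(0\le\lambda\le1).
\end{equation}

\section{Complexity in Nonconvex Optimization}\label{sec:rw}

With full Hessians, cubic regularization needs $O(N)$ iterations \cite{NP}, and this is optimal in high dimension \cite{CDHS1}. With gradients and Hessian-vector products, the bound $\tilde O(\eps^{-7/4})$ for \eqref{eq:goal} was obtained in \cite{AABHM,CDHS}, and for Newton-CG in \cite{ROW}. These bounds, and later ones such as \cite{ZL}, contain at least one factor $\log n$.

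The first-order problem is now well understood. Li and Lin \cite{LL} solve it with $O(N\sqrt\kappa)$ gradients. In high dimension, matching lower bounds were proved by Zhou \cite{Zhou} for deterministic methods, and in \cite{ZWZ,ZSS} for randomized ones. In moderate dimension it pays to reuse old Hessians, as proposed by Doikov, Chayti, and Jaggi \cite{DCJ}. Adil et al.\ \cite{ABSZ} used them as preconditioners and obtained $\tilde O(n+n^{1/3}N)$, and Chen et al.\ \cite{CLLZ} removed the logarithms. Wu et al.\ \cite{Wu} proved the matching lower bound $\Omega(n^{1/3}N)$ for $n\ge C\log N$, over functions with no bound on $\|\nabla^2f\|$. We claim no novelty for these first-order rates, which are the case $\ell=1$ of our results.

Less is known about the curvature condition. Simchowitz, El Alaoui, and Recht \cite{SER} showed that a single eigenvector computation needs a number of products logarithmic in $n$. This does not show that the price must be paid $N$ times. Successive Hessians differ only slightly, and an algorithm can query their difference. To prove \eqref{eq:headline}, we must hide many negative curvature directions in small perturbations of one ill-conditioned matrix, so that each stays hard to find even when its perturbation can be queried separately. This construction (Appendix~\ref{app:second}) is the main new ingredient.

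The closest earlier construction is that of Wu et al.\ \cite{Wu}. They also chain subproblems built from a singular Wishart matrix through a hierarchy of low-dimensional registers. We give a self-contained construction of this type, because we need a bound on $\|\nabla^2 f\|$, second-order subproblems, and two independent tolerances. The analysis of adaptive queries to Wishart matrices originates in \cite{BHSW}, and bounds on the overlap with the kernel appear in \cite{Matvec,Wu}. Masking a spike by a Gaussian matrix is taken from \cite{SER}. Our algorithm combines the outline of \cite{ROW}, the preconditioning idea of \cite{DCJ,ABSZ}, and a proximal term as in \cite{CDHS}.

\section{Preconditioned Newton-CG with Negative Curvature Steps}\label{sec:algo}

As in \cite{ROW}, the method has two components: a CG procedure for a damped Newton system, and a minimum eigenvalue oracle. Each accesses a symmetric matrix $H$ through products, and is given an explicit symmetric approximation $\hH$ of it.

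\subsection{Capped Preconditioned Conjugate Gradient}

Algorithm~\ref{alg:cg} builds the Krylov subspace of preconditioned CG, with a cap on its dimension that contains no logarithm. If the CG iterate promises enough decrease, we step along it. If not, that fact lets us find a point with a small residual in the same subspace.

\begin{algorithm}[ht]
\caption{Capped Preconditioned CG}\label{alg:cg}
\emph{Inputs:} $g$, $H$, $\hH$, and $D\ge1$ with $\|H-\hH\|\le D$.
\begin{enumerate}
\item If $\lmin(\hH)<-2D$, return a corresponding unit eigenvector $d$ with $g^\top d\le0$, and type DEC.
\item Set $M=\hH+3DI$, $\bH=H+2I$, $b=M^{-1}g$, and $s=\lceil2\sqrt D\rceil$. Form $\cK=\operatorname{span}\{(M^{-1}\bH)^ib:0\le i\le s\}$ and the action of $H$ on $\cK$.
\item If $\cK$ contains a unit vector $d$ with $d^\top Hd<-1$, return one with $g^\top d\le0$, and type DEC.
\item Let $y^*$ minimize $q(y)=g^\top y+\frac12y^\top\bH y$ over $\cK$, and set $e=(y^{*\top}\bH y^*)^{1/2}$. If $e\ge1/6$, return $d=y^*/(6e)$ and type DEC.
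\item Define $T:\cK\to\cK$ by $y^\top MTy'=y^\top\bH y'$ for all $y,y'\in\cK$. Return $d=y^*-(I-T)p_s(T)y^*$ and type SOL.
\end{enumerate}
\end{algorithm}

The procedure uses at most $s+1=O(\sqrt D)$ products with $H$.

\subsection{Minimum Eigenvalue Oracle}

We use the following result of Kuczy\'nski and Wo\'zniakowski \cite{KW}, in the form of \cite[Lemma~2]{ROW}. Let $S$ be symmetric with $\|S\|\le3$, and let $\xi\in(0,1)$. With probability at least $1-\delta'$, the Lanczos method from a uniformly random start finds a unit vector $w$ with $w^\top Sw\le\lmin(S)+\xi$, using $\min\{n,O(\xi^{-1/2}\ln(n/\delta'))\}$ products.

\begin{algorithm}[ht]
\caption{Minimum Eigenvalue Oracle}\label{alg:meo}
\emph{Inputs:} $H$, $\hH$, and $D'$ with $\|H-\hH\|\le D'$; threshold $\tau\in(0,D']$; probability $\delta'$.
\begin{enumerate}
\item If $\lmin(\hH)<-2D'$, return a corresponding unit eigenvector.
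\item Set $M=\hH+3D'I$. Run Lanczos on $S=M^{-1/2}(H+\tau I)M^{-1/2}$ with $\xi=\tau/(4D')$, obtaining $w$.
\item If $w^\top Sw\le0$, return $M^{-1/2}w/\|M^{-1/2}w\|$. Otherwise return nothing.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:meo}
Algorithm~\ref{alg:meo} uses $\min\{n,O(\sqrt{D'/\tau}\ln(n/\delta'))\}$ products. Any vector $v$ it returns satisfies $v^\top Hv\le-\tau$. If $\lmin(H)\le-2\tau$, it returns nothing with probability at most $\delta'$.
\end{lemma}
\begin{proof}
A vector returned in Step~1 has curvature below $-D'$. In Step~2 we have $M\succeq D'I$ and $0\preceq M-H-\tau I\preceq4D'I$, so $-3I\preceq S\preceq I$. If a unit vector $z$ has $z^\top Hz\le-2\tau$, then $z^\top Mz\le4D'$. Hence $\lmin(S)\le-\xi$, and the Lanczos bound applies.
\end{proof}

\subsection{Damped Newton-CG}

The main algorithm uses the parameters
\begin{equation}\label{eq:D}
D=\min\Big\{\kappa,\ \max\Big\{\Big(\frac n{\ell G}\Big)^{2/3},\Big(\frac n\ell\Big)^{2/5}\Big\}\Big\},\qquad
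D'=\max\{D,\rho\},\qquad R=\min\{D/4,G\}.
\end{equation}
Note that $D\ge1$, because $\ell\le n$. Set $\mu=1/2$ if $R\ge3$ and $\mu=0$ otherwise. In the first case $G\ge3$, so $\rho=1$. The algorithm works on
\[
\varphi(x)=f(x)+\tfrac\mu2\|x-\bar x\|^2,
\]
where the center $\bar x$ is updated from time to time. The proximal term spends the slack in the gradient tolerance on keeping the iterates close together, so that an old Hessian stays useful for longer.

At a point $x$, both subroutines receive $H=\nabla^2\varphi(x)$. If $D=\kappa$, they receive $\hH=\mu I$. If $D<\kappa$, they receive $\hH=\nabla^2\varphi(\hat x)$, formed with $n$ products at a \emph{snapshot} $\hat x$. Initially $\hat x=x_0$, and before each call we reset $\hat x$ to $x$ if $\|x-\hat x\|>D$. In both cases $\|H-\hH\|\le D$.

\begin{algorithm}[ht]
\caption{Damped Newton-CG}\label{alg:main}
\emph{Inputs:} $x_0$ and $\delta\in(0,1)$. Set $x=\bar x=x_0$.
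\begin{enumerate}
\item If $\|x-\bar x\|>R$, set $\bar x\leftarrow x$.
\item Call Algorithm~\ref{alg:cg} with $g=\nabla\varphi(x)$, and set $x\leftarrow x+d$. If the type is DEC, go to Step~1.
\item If $\rho=\infty$, output $x$. Otherwise call Algorithm~\ref{alg:meo} with $(\tau,\delta')=(\rho/8,1/n)$. If it returns nothing, call it again with $(\rho/4,\delta/(2i^2))$, where $i$ counts the visits to this step. If it again returns nothing, output $x$.
\item Give the returned vector $v$ a sign with $v^\top\nabla\varphi(x)\le0$. Set $x\leftarrow x+(\rho/8)v$ and go to Step~1.
\end{enumerate}
\end{algorithm}

\section{Complexity Analysis}\label{sec:wcc}

\subsection{Properties of Capped CG}

\begin{lemma}\label{lem:cg}
Let Algorithm~\ref{alg:cg} be called with $g=\nabla\varphi(x)$ and $H=\nabla^2\varphi(x)$. If the type is DEC, then $\|d\|\le1$ and $\varphi(x+d)\le\varphi(x)-1/72$. If the type is SOL, then $\|d\|\le1/3$, $\varphi(x+d)\le\varphi(x)$, and $\|\nabla\varphi(x+d)\|\le1$.
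\end{lemma}
\begin{proof}
In Steps 1 and 3 we have $d^\top Hd<-1$, and \eqref{eq:taylor} gives a decrease of at least $1/3$. In the remaining steps,
\[
M\succeq DI,\qquad 0\preceq M-\bH\preceq4DI,\qquad y^\top\bH y\ge\|y\|^2\quad(y\in\cK).
\]
Also $g^\top y^*=-e^2$, and \eqref{eq:taylor} gives $\varphi(x+d)\le\varphi(x)+q(d)$ whenever $\|d\|\le1$. In Step~4, $\|d\|\le1/6$ and $q(d)=-e/6+1/72\le-1/72$.

Consider Step~5, where $e<1/6$. The map $T$ is self-adjoint for the inner product defined by $M$, and its spectrum lies in $(0,1]$. Moreover $y^*=-T^{-1}b$, and $T^ib=(M^{-1}\bH)^ib$ for $i\le s$. Put $y=(I-p_s(T))y^*$ and $z=p_s(T)b$, so that $d=y-z$. Since $y$ is a polynomial of degree $s-1$ in $T$ applied to $b$, we have $M^{-1}(g+\bH y)=b+Ty=z$. Hence $g+\bH d=(M-\bH)z$. By \eqref{eq:ps},
\[
z^\top Mz=y^{*\top}MT^2p_s(T)^2y^*\le\frac{e^2}{(2s+1)^2},
\qquad\text{so}\qquad
\|g+\bH d\|\le\frac{4\sqrt D\,e}{2s+1}\le e .
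\]
Since $|(1-\lambda)p_s(\lambda)|\le1$ on $[0,1]$, we also have $(d-y^*)^\top\bH(d-y^*)\le e^2$. This gives $q(d)\le q(y^*)+e^2/2=0$ and $\|d\|\le2e$. Finally, \eqref{eq:taylor} yields $\|\nabla\varphi(x+d)\|\le e+2\|d\|+\frac12\|d\|^2\le5e+2e^2<1$.
\end{proof}

\subsection{Upper Bound}

\begin{theorem}\label{th:upper}
Let Assumptions~\ref{as:f} and~\ref{as:small} hold. The output of Algorithm~\ref{alg:main} always satisfies $\|\nabla f(x)\|\le\eps_g$, and it satisfies \eqref{eq:goal} with probability at least $1-\delta$. With $D$ as in \eqref{eq:D}, the expected number of oracle calls is
\[
O\Big(\sqrt D\,\big(N\ell+\ln(1/\delta)\big)+n\,\mathbf 1_{\{D<\kappa\}}\Big).
\]
The last term can be dropped if $N\ge\kappa\min\{\kappa,G\}$. For $\eps_H=\infty$, the algorithm is deterministic and the term $\ln(1/\delta)$ is absent.
\end{theorem}
\begin{proof}
\emph{Correctness.} The output satisfies $\|\nabla\varphi(x)\|\le1$. If $\mu=1/2$, then $\|\nabla f(x)\|\le1+(R+1)/2\le R\le G$. If $\mu=0$, then $\varphi=f$. By Lemma~\ref{lem:meo}, the probability of stopping at a point with $\lmin(\nabla^2\varphi)\le-\rho/2$ is at most $\sum_i\delta/(2i^2)\le\delta$. At any other point, $\lmin(\nabla^2f)\ge-\rho/2-\mu\ge-\rho$.

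\emph{Steps.} The value $\varphi(x)$ starts at $f(x_0)$, stays above $\inf f$, and never increases, even when $\bar x$ is reset. Each DEC step lowers it by at least $1/72$. By \eqref{eq:taylor}, each visit to Step~4 lowers it by at least $(\rho/8)^3/3$. So there are $O(N)$ calls of Algorithm~\ref{alg:cg}, at total cost $O(N\sqrt D)$. For finite $\rho$ there are $O(N\rho^{-3})$ visits to Step~3. The path of the iterates has length $O(N)$.

\emph{Eigenvalue computations.} Each first call in Step~3 costs $O(\sqrt{D'/\rho}\ln n)$. If $D\ge\rho$, their total is $O(N\rho^{-7/2}\sqrt D\ln n)=O(N\ell\sqrt D)$. If $D<\rho$, then $G=1$ and $\rho>D=(n/\ell)^{2/3}$, so the total is $O(N\rho^{-3}\ln n)=O(N)$.

A second call can return a vector only if $\lmin(H)\le-\rho/4$. In that case it is made with probability at most $1/n$, and it costs at most $n$. Such calls therefore add at most $1$ to the expected cost of each visit. The one remaining second call ends the run and costs $O(\sqrt{D'/\rho}\ln(ni/\delta))$. Here $\ln(ni)=O(N\rho^{-3}\ln n)$ and $D'/\rho\le D$, so this cost is within the stated bound.

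\emph{Snapshots.} Let $D<\kappa$. We claim that there are $1+O(N/(D\min\{D,G\}))$ snapshots. If $\mu=0$, then $\min\{D,G\}<12$, and the claim follows from the path length.

If $\mu=1/2$, each reset of $\bar x$ lowers $\varphi(x)$ by more than $R^2/4$, so there are at most $4N/R^2$ resets. One pass through the loop moves $x$ by at most $1$. Thus every iterate, including the next center, is within $R+1\le4R/3$ of the current center. Two iterates separated by $j$ resets are therefore within $4R(j+2)/3$ of each other. Consecutive snapshots are more than $D\ge4R$ apart, so at least $D/(4R)$ resets separate them. This proves the claim.

By \eqref{eq:D}, $n\le\ell\sqrt D\cdot D\min\{D,G\}$. The snapshots therefore cost $n+O(N\ell\sqrt D)$, and $n\le N\ell\sqrt D$ when $N\ge\kappa\min\{\kappa,G\}$.
\end{proof}

For $\eps_g=\eps_H=\eps$ and fixed $\Delta,U_H,L_H$, we have $N\asymp\eps^{-3}$ and $\kappa\asymp G\asymp\eps^{-1}$. This gives \eqref{eq:equal}.

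\subsection{Lower Bound}

\begin{theorem}\label{th:lower}
Let Assumption~\ref{as:small} hold, with $\eps_H\ge\sqrt{L_H\eps_g}$ and $n\ge C\ln^2N$. Suppose that a randomized algorithm outputs a point satisfying \eqref{eq:goal} with probability at least $2/3$, for every $f$ satisfying Assumption~\ref{as:f}. Then in the worst case it makes at least
\[
cN\min\{\ell\sqrt\kappa,\ \ell^{2/3}n^{1/3}\}
\]
oracle calls. This remains true if $f$ is required to be smooth and to have compact level sets.
\end{theorem}

The hard functions force the algorithm to solve a long sequence of subproblems, which we call locks. Below, $C_0\ge1$ is an absolute constant, fixed in Appendix~\ref{app:locks}.

\begin{definition}
A \emph{first-order lock} of stiffness $k\ge1$ on $\R^{n_0}$ is a triple $(A,h,\gamma)$ with the following properties.
\begin{itemize}
\item The matrix $A$ is symmetric, with $I\preceq A\preceq C_0k^2I$.
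\item The functions $h,\gamma\ge0$ are smooth and vanish for $\|w\|\ge C_0$. Their derivatives of orders $0$ to $3$ are bounded by $C_0$.
\item We have $\gamma(w)=1$ whenever $\|Aw-\nabla h(w)\|\le1/C_0$.
\end{itemize}
For a \emph{second-order lock}, the last property is required only at points where also $A-\nabla^2h(w)\succeq-I/C_0$.
\end{definition}

\begin{definition}
A random family of locks $(A,h_j,\gamma_j)$, $1\le j\le m$, with a common matrix $A$ is \emph{$\tau$-hard} if, for each $j$, every randomized player wins the following game with probability at most $1/10$. The player is given $h_i$ and $\gamma_i$ for all $i<j$, and makes up to $2m\tau$ adaptive products with $A$. Then, in each of $\tau$ rounds, it names a pair $(w,v)$ and receives $Aw$, $Av$, $h_j(w)$, $\nabla h_j(w)$, and $\nabla^2h_j(w)v$. It wins if some named $w$ lies in the support of $\gamma_j$.
\end{definition}

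\begin{proposition}\label{pr:locks}
There is an absolute constant $k_0$ such that the following holds whenever $k$ divides $n_0$ and $k_0\le k\le n_0^{1/3}$. Put $\lambda=1$ for first order and $\lambda=\ln n_0$ for second order. For each order, there is a $\tau$-hard family of $m\ge2$ locks of stiffness $k$ on $\R^{n_0}$, with $ck\lambda\le\tau\le n_0$ and $m\ge cn_0/(k\lambda)$.
\end{proposition}

\begin{proposition}\label{pr:chain}
Take a family as in Proposition~\ref{pr:locks}. Let $\sigma\ge1$ satisfy $k^2\le\sigma m$, let $J\ge4$ be a power of two, and let $n\ge\max\{2n_0,C\ln^2J\}$. There is a random smooth coercive function $F$ on $\R^n$ with
\[
F(0)-\inf F\le CJ,\qquad\|\nabla^2F\|\le Ck^2,\qquad\|\nabla^3F\|\le C,
\]
and with the following property. Any algorithm making at most $J\tau/48$ oracle calls has probability at most $3/10$ of querying a point where $\|\nabla F\|\le1/\sigma$ and, in the second-order case, $\nabla^2F\succeq-I$.
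\end{proposition}

Proposition~\ref{pr:chain} is proved in Appendix~\ref{app:chain}, and Proposition~\ref{pr:locks} in Appendix~\ref{app:locks}.

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Here $G=1$. Take $x_0=0$, and count the output as one more query. Put $\ell'=\rho^{-7/2}\ln n$, and suppose first that $\ell'\ge1$. Use second-order locks, with
\[
\sigma=\rho^2,\qquad J\asymp N\rho^{-3},\qquad
k=\Big\lfloor c\min\big\{\sqrt{\kappa/\rho},\ (\rho^2n/\ln n)^{1/3}\big\}\Big\rfloor,
\]
and let $n_0$ be the largest multiple of $k$ not exceeding $n/2$. For small $c$ we have $k^2\le\sigma m$, and also $k\le n_0^{1/3}$, since $\rho^2\le\ln n$. Assumption~\ref{as:small} and the lower bound on $n$ give $k\ge k_0$ and $J\ge4$.

Let $f(x)=\rho\beta^2F(x/\beta)$, where $\beta=C\rho$ and $C\ge1$ bounds $\|\nabla^3F\|$. Then $\|\nabla^3f\|\le1$. If the constants in $k$ and $J$ are small enough, then also $\|\nabla^2f\|\le\kappa$ and $f(0)-\inf f\le N$. A point satisfying \eqref{eq:goal} for $f$ corresponds to one with $\|\nabla F\|\le1/\sigma$ and $\nabla^2F\succeq-I$. By Proposition~\ref{pr:chain}, the number of calls is at least
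\[
cJk\ln n\asymp N\min\{\ell'\sqrt\kappa,\ \ell'^{\,2/3}n^{1/3}\},
\]
and $\ell'\ge\ell/2$.

If $\ell'<1$, then $\ell<2$. Repeat the argument with first-order locks, with $\rho$ replaced by $1$, and with $k=\lfloor c\min\{\sqrt\kappa,n^{1/3}\}\rfloor$.
\end{proof}

\begin{corollary}\label{cor:main}
Under the hypotheses of Theorem~\ref{th:lower}, and if $N\ge\kappa$, the least number of oracle calls that guarantees \eqref{eq:goal} with probability $2/3$ is
\[
\Theta\big(N\min\{\ell\sqrt\kappa,\ \ell^{2/3}n^{1/3}\}\big),
\]
with absolute implied constants.
\end{corollary}
\begin{proof}
When $G=1$, we have $D=\min\{\kappa,(n/\ell)^{2/3}\}$. Run Algorithm~\ref{alg:main} with $\delta=1/6$, and stop it at six times the bound of Theorem~\ref{th:upper}. Markov's inequality gives the upper bound, and Theorem~\ref{th:lower} gives the lower bound.
\end{proof}

The choice $\eps_H=\sqrt{L_H\eps_g}$ gives $\ell=1+\ln n$, and hence \eqref{eq:headline}.

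\section{Discussion}\label{sec:disc}

Corollary~\ref{cor:main} identifies the exact price of the curvature condition. That price disappears once $\eps_H$ exceeds $\sqrt{L_H\eps_g}$ by a factor $(\ln n)^{2/7}$. It can be expressed through the single parameter $\ell$, in both moderate and high dimension.

Three limitations remain. First, we have no matching lower bound when $\eps_H/\sqrt{L_H\eps_g}\to0$. Our second-order locks use the gradient condition to confine $w$, and Theorem~\ref{th:upper} shows that the dependence on $n$ does change in that regime. Second, Theorem~\ref{th:lower} needs $n\ge C\ln^2N$, whereas the first-order bound of \cite{Wu} needs only $n\ge C\ln N$. Third, Algorithm~\ref{alg:main} uses $L_H$ and $U_H$, which the method of \cite{ROW} does not need. When $D<\kappa$, it also stores and factors an $n\times n$ matrix. Its optimality concerns oracle calls, not arithmetic.

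\appendix

\section{Chaining the Locks: Proof of Proposition~\ref{pr:chain}}\label{app:chain}

One variable of $F$ acts as a clock, and each integer date has a secret key. The function decreases with the clock at points that hold the current key, and increases at other points. Opening a lock reveals the next key. The gap between the two kinds of points grows linearly with time, so we store it in wells whose widths range over geometrically growing scales. This keeps the derivatives bounded and the dimension small.

\subsection{The Construction}

Write $J=2^L$ and $d_0=\lfloor n/(13(L+1))\rfloor$. The variables are a scalar $t$, which enters through the clock $s=t/\sigma$; a vector $w\in\R^{n_0}$; and six registers $x_{i,0},\dots,x_{i,5}\in\R^{d_0}$ for each level $0\le i\le L$. Each leftover coordinate adds half its square to $F$ and will be ignored.

Fix a smooth nondecreasing function $S$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Fix smooth nonincreasing functions $\chi,\phi,\psi,\pi\ge0$ on $[0,\infty)$ such that
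\begin{itemize}
\item $\chi=1$ on $[0,1]$ and $\chi=0$ on $[4,\infty)$;
\item $\phi=1$ on $[0,\frac1{16}]$ and $\phi=0$ on $[\frac18,\infty)$;
\item $\psi=1$ on $[0,\frac18]$ and $\psi=0$ on $[\frac14,\infty)$;
\item $\pi'\le-4$ on $[0,4]$ and $\pi=0$ on $[5,\infty)$.
\end{itemize}

\paragraph{Keys.}
A \emph{node} is a pair $a=(i,j)$ with $0\le i\le L$ and $1\le j\le2^{L-i}$. It has level $i(a)=i$ and date $|a|=j2^i$. Unless it is the root $(L,1)$, it has a parent $a^+=(i+1,\lceil j/2\rceil)$. The nodes have independent keys $u_a$, uniform on the unit sphere of $\R^{d_0}$. Put
\[
r_i=2^{2i/3},\qquad\zeta_a=\|x_{i,\,j\bmod6}/r_i-u_a\|^2,
\]
and write $\phi_a,\psi_a,\pi_a$ for $\phi(\zeta_a),\psi(\zeta_a),\pi(\zeta_a)$. By convention, $\phi_{(0,j)}=\psi_{(0,j)}=1$ for $j\le0$, and $\phi_{(0,j)}=0$ for $j>J$. We write $a\to a'$ if $|i(a)-i(a')|\le1$ and $|a'|\le|a|$. This includes $a\to a$.

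\paragraph{Time windows.}
Let $s_a=2^{-i}s-j$, and call $a$ \emph{awake} if $s_a\in[-1,3]$. Set $\omega_a=S(s_a+2)S(4-s_a)$. This equals $1$ when $a$ is awake and vanishes unless $s_a\in(-2,4)$. Define
\[
\nu_{(0,j)}=\int_{s-j}^{s-j+1}S\quad(j\in\mathbb Z),\qquad
\nu_a=S(s_a)\quad(i\ge1),\qquad
b_a=2^i(\nu_a-\nu_{a^+}),
\]
with $\nu_{a^+}=0$ for the root. Since $\nu_{a^+}\le S(s_a/2)\le S(s_a)\le\nu_a$, we have $b_a\ge0$. Moreover, $b_a=0$ unless $a$ is awake or is the root. By telescoping, $\sum_ab_a\le J$. Finally, let $\varpi_j=S(2(s-j)+1)S(3-2(s-j))$. It equals $1$ for $s\in[j,j+1]$ and vanishes outside $(j-\frac12,j+\frac32)$.

\paragraph{Locks.}
For each \emph{epoch} $e$ with $0\le e<J/(4m)$, draw an independent copy of the hard family, with matrix $A_e$. An index $j<J$ of the form $4me+2l$, with $1\le l\le m$, is \emph{locked}, and $(h_j,\gamma_j)$ denotes the $l$th lock of epoch $e$. For the other indices $0\le j<J$, put $h_j\equiv0$ and $\gamma_j\equiv1$. The number $J'$ of locked indices is at least $J/8$.

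For $s\in[4me,4m(e+1)]$, set
\[
A(s)=A_e+S(s/m-4e-3)(A_{e+1}-A_e),
\]
except that $A(s)$ is constant for $s\le0$ and from the start of the last epoch on. If $j$ is locked in epoch $e$, then $A(s)=A_e$ on the support of $\varpi_j$. With $K=C_0k^2$, let
\[
Q(s,w)=\tfrac K2\|w\|^2-\tfrac12\chi(\|w\|^2/K^2)\,w^\top(KI-A(s))w .
\]
Then $Q=\frac12w^\top A(s)w$ for $\|w\|\le K$. Since $\chi'\le0$ and $I\preceq A(s)\preceq KI$, we have everywhere
\begin{equation}\label{eq:Q}
Q\ge\tfrac12\|w\|^2,\qquad w^\top\nabla_wQ\ge\|w\|^2 .
\end{equation}

Let $\Lambda=C_0(1+C_0\pi(0))$, and let $\Omega$ be an absolute constant chosen below. The hard function is
\begin{align*}
F={}&\Omega\int_0^s(2S-1)+\sum_{i,q}\frac{\|x_{i,q}\|^2}{2r_i}+\Lambda Q(s,w)-2\Omega\sum_ab_a\phi_a\\
&-\sum_{a\to a'}r_{i(a')}\,\omega_a\omega_{a'}\psi_a\pi_{a'}
-\sum_{j=0}^{J-1}\varpi_j\psi_{(0,j)}\big(\Lambda h_j(w)+\gamma_j(w)\pi_{(0,j+1)}\big).
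\end{align*}

\subsection{Smoothness and Stationary Points}

At any value of $s$, the last three sums have $O(1)$ nonzero terms per level. A term at level $i$ has size $O(2^i)$, and each derivative contributes a factor $O(1/r_i)$. The series $\sum2^ir_i^{-2}$ and $\sum2^ir_i^{-3}$ converge, so these sums have bounded second and third derivatives.

The second term of $Q$ is supported in $\|w\|\le2K$. Since $\sigma m\ge K/C_0$, its derivatives of order $p\le3$ in $(t,w)$ are $O(K^{3-p})$. Thus $\|\nabla^2F\|\le Ck^2$ and $\|\nabla^3F\|\le C$. We also have $F(0)\le0$ and $F\ge-CJ$, and $F$ is coercive.

\begin{lemma}\label{lem:stat}
If $\Omega$ is large enough, then $\phi_{(0,J)}>0$ at every point where $\|\nabla F\|\le1/\sigma$ and, in the second-order case, $\nabla^2F\succeq-I$.
\end{lemma}
\begin{proof}
Fix such a point.

\emph{Step 1: keys.} Let $a'$ be an awake node of level $i$, and let $y$ be its register divided by $r_i$. No other node using this register contributes to $F$ at this value of $s$. As a function of $y$, therefore, $F=\frac{r_i}2\|y\|^2+\Phi(\zeta_{a'})$. Here $\Phi'\ge0$, because $\phi,\psi,\pi$ are nonnegative and nonincreasing. We have
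\[
\nabla_yF=(r_i+2\Phi')(y-u_{a'})+r_iu_{a'},\qquad\|\nabla_yF\|\le r_i .
\]
Hence $\|y-u_{a'}\|\le2r_i/(r_i+2\Phi')$, and in particular $\zeta_{a'}\le4$. If $F$ contains the term $-r_i\pi_{a'}$ with its other factors equal to $1$, then $\Phi'\ge4r_i$, so $\zeta_{a'}<1/16$. Since $\phi_a>0$ implies $\psi_a=1$, we obtain
\begin{equation}\label{eq:back}
a,a'\text{ awake},\quad a\to a',\quad\phi_a>0\quad\Longrightarrow\quad\phi_{a'}=1 .
\end{equation}

\emph{Step 2: locks.} We claim that
\begin{equation}\label{eq:fwd}
0\le j<J,\quad s\in[j,j+1],\quad\phi_{(0,j)}>0\quad\Longrightarrow\quad\phi_{(0,j+1)}=1 .
\end{equation}
By Step~1, it suffices to show that $\gamma_j(w)=1$, so let $j$ be locked. No other locked index is active at this $s$. By \eqref{eq:Q}, we must have $\|w\|<C_0$. Then
\[
\nabla_wF=\Lambda(A_ew-\nabla h_j(w))-\pi_{(0,j+1)}\nabla\gamma_j(w),
\]
and similarly for $\nabla^2_{ww}F$. By the choice of $\Lambda$, the conditions in the definition of a lock hold. Hence $\gamma_j(w)=1$.

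\emph{Step 3: the clock.} We have $\sum_{j\in\mathbb Z}\nu'_{(0,j)}=1$ and $\sum_{j\le0}\nu'_{(0,j)}=1-S(s)$. Regrouping $\sum_ab_a'\phi_a$ gives
\begin{equation}\label{eq:slope}
\partial_sF=\Omega\Big(1-2\sum_{j\in\mathbb Z}\nu'_{(0,j)}\phi_{(0,j)}\Big)
+2\Omega\sum_{a\ne\text{root}}2^{i(a)}\nu'_{a^+}(\phi_a-\phi_{a^+})+\mathcal R,
\end{equation}
where $\mathcal R$ comes from $\Lambda Q$ and the last two sums in $F$. Those two sums contribute $O(1+\sum_ir_i2^{-i})=O(1)$. The term $\partial_sQ$ is nonzero only when no locked index is active. In that case \eqref{eq:Q} gives $\|w\|\le1/(\sigma\Lambda)$, so $\Lambda|\partial_sQ|=O(K/(m\sigma^2))=O(1)$. Thus $|\mathcal R|\le C_1$, with $C_1$ independent of $\Omega$. Take $\Omega=C_1+2$, and recall that $|\partial_sF|=\sigma|\partial_tF|\le1$.

If $\nu'_{a^+}\ne0$, then $a$ and $a^+$ are awake, and $a^+\to a$. By \eqref{eq:back}, the second sum in \eqref{eq:slope} is nonnegative. Let $j=\lfloor s\rfloor$. Only $j$ and $j+1$ contribute to the first sum. If $\phi_{(0,j)}=\phi_{(0,j+1)}=0$, then $\partial_sF\ge2$, which is impossible. So one of these two values is positive, and $j\le J$.

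Suppose that $j<J$. By \eqref{eq:back}, \eqref{eq:fwd}, and our conventions, both values equal $1$. Any parent with $\nu'_{a^+}\ne0$ has the form $(i,\lfloor2^{-i}s\rfloor)$. It is reached from $(0,j)$ along the awake nodes $(l,\lfloor2^{-l}s\rfloor)$, $0\le l\le i$, whose dates are nonincreasing. By \eqref{eq:back}, $\phi_{a^+}=\phi_a=1$. The second sum therefore vanishes and $\partial_sF\le-2$, which is impossible. Hence $j=J$ and $\phi_{(0,J)}>0$.
\end{proof}

\subsection{Counting Queries}

Let $F_p$ be obtained from $F$ by deleting every term with a factor $\phi_a$ or $\psi_a$ such that $|a|>p$. Then $F_p$ involves only the locks with indices at most $p$. It involves keys of date greater than $p$ only through the product $\gamma_p(w)\pi_{(0,p+1)}$.

Consider a modified oracle with a state $p$, initially $0$. It answers each query using $F_p$. If $p<J$ and the query has $w\in\operatorname{supp}\gamma_p$, we say that index $p$ is \emph{opened}, and $p$ then increases by one. Run the algorithm against this oracle, with $\mathcal Q\le J\tau/48$ queries.

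Call a query \emph{premature} if it is made in state $p$ and has $\zeta_a\le1/4$ for some $a$ with $|a|>p$. As long as the state is below $|a|$, the queries do not depend on $u_a$. A uniform unit vector lies within distance $1/2$ of a fixed point with probability at most $e^{-3d_0/8}$. So a premature query occurs with probability at most $2J\mathcal Qe^{-3d_0/8}$. This is at most $1/10$, because $\tau\le n$ and $n\ge C\ln^2J$.

If there is no premature query, all answers agree with those for $F$. By Lemma~\ref{lem:stat}, the algorithm can then succeed only after opening all $J$ indices.

A query \emph{touches} epoch $e$ if $A_e$ has nonzero weight in $A(s)$. Each query touches at most two epochs. Call a locked index $j$ \emph{cheap} if it is opened within $\tau$ queries in state $j$, and its epoch was touched at most $m\tau$ times before that state. A player in the game for lock $j$ can simulate the run until $j$ is opened. It samples the keys and the other epochs itself, and it uses two products with $A_e$ for each touch. So each locked index is cheap with probability at most $1/10$.

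At most $\mathcal Q/\tau$ indices receive more than $\tau$ queries. At most $2\mathcal Q/(m\tau)$ epochs are touched more than $m\tau$ times, and they contain at most $2\mathcal Q/\tau$ locked indices. If all indices are opened, then at least $J'-3\mathcal Q/\tau\ge J'/2$ are cheap. By Markov's inequality, this has probability at most $1/5$. The total probability of success is at most $3/10$. \qed

\section{Hard Families of Locks: Proof of Proposition~\ref{pr:locks}}\label{app:locks}

In this appendix we write $n$ for $n_0$. Put $r=n/k\ge n^{2/3}$ and $\eta=10^{-10}$. Taking $k_0$ large makes $n$ large, and $o(1)$ refers to $n\to\infty$. An event is \emph{overwhelming} if it fails with probability $O(e^{-n^c})$.

We use the following standard facts. Let $Y$ be a $p\times q$ standard Gaussian matrix, $\xi$ a standard Gaussian vector, and $Z$ a fixed matrix. Each statement fails with probability at most $2e^{-x^2/2}$ \cite{DS,HMT}:
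\begin{gather}
\text{for $p\ge q$, all singular values of $Y$ are within $\sqrt q+x$ of $\sqrt p$;}\label{eq:G1}\\
\|ZY\|\le\|Z\|_F+(\sqrt q+x)\|Z\|;\qquad\|Z\xi\|\le\|Z\|_F+x\|Z\|.\label{eq:G2}
\end{gather}

The formulas below define locks on an overwhelming event. Off that event, we replace the whole family by copies of the trivial lock $(I,0,\chi(\|w\|^2))$. This changes winning probabilities by $o(1)$, so we may analyze the game for the original formulas. The constant $C_0$ is chosen last, large enough for all the bounds.

\subsection{The Kernel of a Wishart Matrix}

Let $W=YY^\top/n$, where $Y$ is an $n\times(n-r)$ standard Gaussian matrix. Let $P$ be the projector onto $\ker W$, which has dimension $r$.

Apply \eqref{eq:G1} to the first $n-i$ columns of $Y$, with $x=i/(4\sqrt n)$. It follows that, overwhelmingly, the $(i+1)$st smallest eigenvalue of $W$ is at least $(i/4n)^2$ for all $r\le i<n$. Also $\|W\|\le9$ overwhelmingly. On this event, the nonzero eigenvalues of $k^2W$ are at least $1/16$. By \eqref{eq:ps}, the matrix $W_s=p_s(W/9)$ then satisfies
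\begin{equation}\label{eq:filter}
PW_s=P,\qquad\|W_s\|\le1,\qquad\|W_s-P\|\le\frac{6k}s,\qquad\|W_s\|_F^2\le r+\frac{12n}s .
\end{equation}
For the last bound, sum $\min\{1,(6n/si)^2\}$ over $i\ge1$. A product with $W_s$ costs $s$ products with $W$.

\begin{lemma}\label{lem:kernel}
Let a player have private randomness independent of $W$, including a matrix $Z$ and a standard Gaussian vector $\xi$. It makes at most $5\eta n$ adaptive products with $W$, such that $\xi$ is independent of $W$, $Z$, and these queries. It then makes at most $5\eta k$ further products, which may depend on $\xi$. Let $P_V$ project onto the span of all the queried vectors. Then, except with probability $e^{-cr}$,
\[
\|P_VPZ\xi\|\le20\sqrt{\eta r}\,\|PZ\|.
\]
\end{lemma}
\begin{proof}
We may take the queries $v_1,v_2,\dots$ to be orthonormal. Let $W^{(0)}=W$ and
\[
W^{(t)}=W^{(t-1)}-\frac{W^{(t-1)}v_tv_t^\top W^{(t-1)}}{v_t^\top W^{(t-1)}v_t}.
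\]
Given the earlier answers, $Wv_t$ and $W^{(t-1)}v_t$ determine each other. The matrix $W^{(t)}$ vanishes on $v_1,\dots,v_t$. Given the first $t$ answers, its restriction to their orthogonal complement is distributed as $\tilde Y\tilde Y^\top/n$, with $\tilde Y$ standard Gaussian of size $(n-t)\times(n-r-t)$; compare \cite{BHSW}. Indeed, $W^{(1)}=Y(I-zz^\top)Y^\top/n$ with $z=Y^\top v_1/\|Y^\top v_1\|$. Given $Y^\top v_1$, the components of the other rows along $z$ and orthogonal to $z$ are independent Gaussians, and $Wv_1$ reveals only the former. Induction gives the claim.

The kernel of this restriction is therefore a uniformly random $r$-dimensional subspace of the complement. Let $\Pi_t$ be its projector. If $Wx=0$, then $W^{(t)}x=0$, so the component of $x$ in the complement lies in the range of $\Pi_t$. Hence $\|Pv_{t+1}\|\le\|\Pi_tv_{t+1}\|$. By \cite[Lemma~2.2]{DG}, we have $\|\Pi_tv_{t+1}\|^2\le4r/(n-t)\le8/k$, except with conditional probability $e^{-r/2}$.

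Let $P_0$ and $P_1$ project onto the spans of the $v_t$ in the two phases. A union bound gives $\|P_0P\|_F^2\le40\eta r$ and $\|P_1P\|^2\le40\eta$. By \eqref{eq:G2}, except with probability $e^{-cr}$,
\[
\|P_0PZ\xi\|\le(\sqrt{40}+1)\sqrt{\eta r}\,\|PZ\|,\qquad\|PZ\xi\|\le2\sqrt r\,\|PZ\|.
\]
The result follows because $P_V=P_0+P_1$ and $3\sqrt{40}+1<20$.
\end{proof}

\subsection{First-Order Locks}

Let $\tau=\lfloor\eta k\rfloor$ and $a_j=W_\tau g_j/\sqrt r$, where the $g_j$ are independent standard Gaussian vectors. By \eqref{eq:G1}--\eqref{eq:filter}, overwhelmingly $\|Pa_j\|\ge0.9$ and $\|a_j\|\le C_2$, for an absolute constant $C_2\ge1$. With $s=\lceil120C_2k\rceil$, put
\begin{gather*}
A=I+320C_2k^2W,\qquad z_j=W_sa_j,\\
h_j(w)=\chi\Big(\frac{\|w\|^2}{4C_2^2}\Big)(a_j^\top w+4C_2^2),\qquad
\gamma_j(w)=\chi(25\|w-z_j\|^2).
\end{gather*}
Both $z_j$ and $A^{-1}a_j$ are within $1/20$ of $Pa_j$. Since $w^\top\nabla h_j(w)\le C_2\|w\|$, the condition $\|Aw-\nabla h_j(w)\|\le1/20$ forces $\|w\|<2C_2$. In that ball $\nabla h_j=a_j$, so $\|w-z_j\|\le3/20$ and $\gamma_j(w)=1$. Thus we have a lock.

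Take $m=\lfloor cn/k\rfloor$ with $c$ small. A player with access to $W$ can compute the earlier locks and simulate the first phase of the game for lock $j$ with at most $\eta n$ products, without using $g_j$. It can then compute $a_j$ and simulate the $\tau$ rounds with $3\tau$ more products. A winning $w$ is within $0.45$ of $Pa_j$ and is among the queried vectors, so $\|P_VPa_j\|\ge0.45$. But $Pa_j=Pg_j/\sqrt r$, and Lemma~\ref{lem:kernel} with $Z=I$ gives $\|P_VPa_j\|\le20\sqrt\eta$. The winning probability is therefore $o(1)$.

\subsection{Second-Order Locks}\label{app:second}

We plant a weak negative spike along a vector of $\ker W$, and mask it with a Gaussian matrix acting on a space of dimension $d\gg r$. On the whole space the mask dominates the spike. On $\ker W$ the spike dominates the mask. To increase its overlap with the spike by a constant factor, a player must in effect project onto $\ker W$ once more, at a cost of order $k$.

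Let $\theta=10^{-3}$ and $d=r/\eta$. Let $\Xi$ be an $n\times d$ matrix with independent $N(0,1/d)$ entries, and put
\[
B=W_{\lceil\eta^2k\rceil}\Xi,\qquad B'=W_{\lceil\eta k\rceil}\Xi,\qquad
\tilde P=(W_{12k})^{\lceil3\log_2n\rceil}.
\]
Let $\mathcal G$ be the event, depending only on $(W,\Xi)$, on which the spectral bounds for $W$ hold,
\[
\|B\|\le6/\sqrt\eta,\qquad\|B'\|\le6,\qquad\|\Xi\|\le3\sqrt n,
\]
and $\Xi^\top$ restricted to $\ker W$ has singular values in $[0.9,1.1]$. By \eqref{eq:G1}--\eqref{eq:filter}, this event is overwhelming. On it, $PB=PB'=P\Xi$ and $\|\tilde P-P\|\le n^{-3}$.

For each lock (we drop the index $j$), independently draw a standard Gaussian vector $g\in\R^n$ and a matrix $X=(X_0+X_0^\top)/\sqrt{2d}$, with $X_0$ standard Gaussian of size $d\times d$. Set
\[
u=\Xi^\top\tilde Pg/\sqrt r,\qquad M=X+\theta uu^\top,\qquad b=Bu .
\]
With $C_3=1+144/\eta$ and a large absolute constant $C_4$, define
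\begin{gather*}
A=C_3I+C_4k^2W,\qquad E=BMB^\top+(C_3-\theta/4)I,\\
h(w)=\tfrac12\chi(\|w\|^2)\,w^\top Ew,\qquad
\gamma(w)=\chi(\|w\|^2/4)\big(1-\chi(64(b^\top w)^2)\big).
\end{gather*}

\begin{lemma}
Overwhelmingly, $(A,h,\gamma)$ is a second-order lock.
\end{lemma}
\begin{proof}
Let $z=Pg/\sqrt r$. Overwhelmingly, $\|z\|=1+o(1)$, $\|u-\Xi^\top z\|=o(1)$, and $\|X\|\le3$. Thus $\|M\|\le4$ and $E\succeq0$. The compression of $X$ to the $r$-dimensional space $\Xi^\top\ker W$ overwhelmingly has norm at most $3\sqrt{r/d}$. Hence $\|PBXB^\top P\|\le4\sqrt\eta\le\theta/20$.

On $(\ker W)^\perp$ we have $k^2W\succeq I/16$, and $\|BXB^\top\|$ is bounded by a constant. Splitting a vector along $\ker W$ and its complement shows that $C_4k^2W-BXB^\top\succeq-\theta I/8$ when $C_4$ is large. The matrix
\[
H=A-E=\tfrac\theta4I+C_4k^2W-BXB^\top-\theta bb^\top
\]
therefore satisfies $H\succeq\frac\theta8I-\theta bb^\top$. Also $z^\top Hz\le(0.3-0.9^4+o(1))\theta$, so $\lmin(H)\le-\theta/3$.

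Suppose that $\|Aw-\nabla h(w)\|\le\theta/16$ and $A-\nabla^2h(w)\succeq-\theta I/16$. The first condition excludes $\|w\|\ge2$, where $\nabla h=0$. The second excludes $\|w\|\le1$, where $A-\nabla^2h=H$. Since $E\succeq0$, $\chi\le1$, and $\chi'\le0$,
\[
\tfrac\theta{16}\|w\|\ge w^\top(Aw-\nabla h(w))\ge w^\top Hw\ge\tfrac\theta8\|w\|^2-\theta(b^\top w)^2 .
\]
Hence $(b^\top w)^2\ge1/16$ and $\gamma(w)=1$.
\end{proof}

\begin{lemma}\label{lem:amp}
Let a player know $\Xi$ and have further private randomness independent of $(W,g,X)$. It makes at most $4\eta n$ products with $W$. It then takes $T\le ck\ln n$ steps, each consisting of one product with $W$ and one with $M$. If $c$ is small enough, then with probability $1-o(1)$ the projection of $u$ onto the span of the queries to $M$ has norm $o(1)$.
\end{lemma}
\begin{proof}
\emph{Step 1: Gaussian observations.} Take the queries $y_1,\dots,y_T$ to $M$ to be orthonormal, and let $s_i=u^\top y_i$. Let $\Pi_i$ project onto the complement of $y_1,\dots,y_{i-1}$. Since $M$ is symmetric, only $\Pi_iMy_i$ is new at step $i$. Condition on $(W,\Xi,g)$ and the past. By orthogonal invariance, the compression of $X$ to the range of $\Pi_i$ has its original law. Thus
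\[
\Pi_iMy_i\sim N\big(\theta s_i\Pi_iu,\ (\Pi_i+y_iy_i^\top)/d\big).
\]
The player can generate this vector from the observation $o_i=\theta\sqrt d\,s_iu+\xi_i$, where $\xi_i\sim N(0,I_d)$ is independent noise. It projects $o_i$, adds independent noise along $y_i$, and rescales. So we may assume that it observes $o_i$.

Let $\bar s_i$ be $s_i$ rounded toward zero to a multiple of $n^{-2}$, and replace $s_i$ by $\bar s_i$ in $o_i$. On the overwhelming event $\|u\|\le2$, this changes the law of the process by $O(T\sqrt d\,n^{-2})=o(1)$ in total variation.

Divide the steps into blocks of length $k'=\lceil\eta k\rceil$, and put
\[
\beta_i=n^{-1/4}\eta^{-2\lceil i/k'\rceil}.
\]
For small $c$ we have $\beta_T\le n^{-1/5}$. It suffices to show that, with probability $1-o(1)$, $\sum_{l\le i}\bar s_l^2\le\beta_i$ for all $i\le T$.

\emph{Step 2: fixing the coefficients.} Suppose that the first violation occurs at step $i$, with $(\bar s_1,\dots,\bar s_i)=\alpha$. When $\|u\|\le2$, there are at most $T(5n^2)^T=e^{O(k\ln^2n)}$ possible pairs $(i,\alpha)$. Fix one, and write $\beta=\beta_i$ and $\sigma_l=\theta\sqrt d\,\alpha_l$.

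Let $\PP_\alpha$ be the experiment in which $o_l=\sigma_lu+\xi_l$ for all $l<i$, with these fixed coefficients. On the event in question, it agrees with the true experiment run with the same noise. On that event, the unit vector $y=\sum_{l\le i}\alpha_ly_l/\|\alpha\|$ satisfies $y^\top u\ge\|\alpha\|>\sqrt\beta$, because we rounded toward zero. We will show that
\begin{equation}\label{eq:target}
\PP_\alpha\big(\mathcal G,\ y^\top u>\sqrt\beta\big)\le2e^{-c\beta r}.
\end{equation}
Since $\beta r\ge n^{5/12}$ and $k\le n^{1/3}$, a union bound then completes the proof.

\emph{Step 3: the posterior.} Given $(W,\Xi)\in\mathcal G$, we have $u\sim N(0,\Sigma)$, where $\Sigma=\Xi^\top\tilde P^2\Xi/r$ and $\|\Sigma\|\le2/r$. Put
\[
\Gamma=\sum_{l<i}\sigma_l^2\le\theta^2d\beta,\qquad
\zeta=\sum_{l<i}\sigma_lo_l,\qquad
\Sigma'=\Sigma(I+\Gamma\Sigma)^{-1}.
\]
Given also the observations and the private randomness, $y$ is determined and $u\sim N(\Sigma'\zeta,\Sigma')$. So $y^\top(u-\Sigma'\zeta)>\sqrt\beta/2$ with probability at most $e^{-\beta r/16}$. It remains to bound the probability of
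\[
\mathcal B=\mathcal G\cap\{y^\top\Sigma'\zeta>\sqrt\beta/2\}.
\]

Let $\QQ$ be the experiment in which the $o_l$ are standard Gaussian vectors independent of everything else. Note that $\Gamma\|\Sigma\|=o(1)$. Given $(W,\Xi)\in\mathcal G$, the likelihood ratio of the observations has second moment
\[
\mathbb E\,e^{\Gamma u^\top u'}=\det(I-\Gamma^2\Sigma^2)^{-1/2}\le e^{d\Gamma^2\|\Sigma\|^2}=e^{o(r)},
\]
where $u,u'$ are independent $N(0,\Sigma)$ vectors. By Cauchy--Schwarz, $\PP_\alpha(\mathcal B)\le e^{o(r)}\QQ(\mathcal B)^{1/2}$. So \eqref{eq:target} follows if $\QQ(\mathcal B)\le e^{-cr}$.

\emph{Step 4: the experiment $\QQ$.} Separate the earlier blocks from the block containing $i$, and write
\[
\zeta=\sqrt{\Gamma_1}\,\xi'+\sqrt{\Gamma_2}\,\xi'',\qquad
\Gamma_1\le\eta^2\theta^2d\beta,\qquad\Gamma_2\le\theta^2d\beta .
\]
Here $\xi'$ and $\xi''$ are standard Gaussian under $\QQ$. Except with probability $e^{-cr}$, both have norm at most $2\sqrt d$. Let $\Sigma_0=\Xi^\top P\Xi/r$. On $\mathcal G$ we have $\|\Sigma'-\Sigma_0\|=o(1/r)$, so
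\[
\|(\Sigma'-\Sigma_0)\zeta\|=o(\sqrt\beta),\qquad
\sqrt{\Gamma_1}\,\|\Sigma_0\xi'\|\le\eta\theta\sqrt{d\beta}\cdot\frac{4\sqrt d}r=4\theta\sqrt\beta .
\]

Under $\QQ$, the observations are private randomness independent of $W$. Before the current block, the player makes at most $4\eta n+T\le5\eta n$ products with $W$, and they do not depend on $\xi''$. After $y$ is determined, let the player also compute $B'y=W_{k'}\Xi y$ and query this vector. From the start of the block, it has then made at most $2k'+1\le5\eta k$ products. Lemma~\ref{lem:kernel} with $Z=\Xi$ shows that on $\mathcal G$, except with probability $e^{-cr}$,
\[
y^\top\Sigma_0\xi''=\frac{(B'y)^\top P\Xi\xi''}r\le\frac{6\cdot20\cdot1.1\sqrt{\eta r}}r=\frac{132}{\sqrt d}.
\]
Adding the three contributions gives $y^\top\Sigma'\zeta\le(136\theta+o(1))\sqrt\beta<\sqrt\beta/2$. Hence $\QQ(\mathcal B)\le e^{-cr}$.
\end{proof}

To finish, take $\tau=\lfloor ck\ln n\rfloor$ and $m=\lfloor cn/(k\ln n)\rfloor$ with $c$ small, and consider the game for lock $j$. Forming $B$ takes at most $2\eta n$ products with $W$. Each earlier lock takes $O(k\ln n)$ products, so the earlier locks and the first phase of the game take at most $2\eta n$ more. Each round can be answered from $Ww$, $Wv$, $MB^\top w$, and $MB^\top v$. Lemma~\ref{lem:amp} therefore applies with $T=2\tau$.

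A winning $w$ satisfies $|u^\top B^\top w|\ge1/8$ and $\|B^\top w\|\le24/\sqrt\eta$. The projection of $u$ onto the span of the queries to $M$ would then have norm at least $\sqrt\eta/192$. This has probability $o(1)$, so the family is $\tau$-hard. \qed

\end{document}
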